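\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\Frob}{Frob}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\FT}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fP}{\mathfrak{P}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\title[Wildly ramified Carayol representations]{The Local Langlands Correspondence for Wildly Ramified Carayol Representations of $\GL(n)$}
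\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a local field of characteristic $p$ and let $n$ be a multiple of $p$. We determine the Langlands parameter of every supercuspidal representation of $\GL(n,F)$ whose Swan conductor $m$ is prime to $n$. The local Fourier transform of the parameter is induced from a quasi-character of a tame extension of degree $n+m$, and we give this quasi-character in terms of the cuspidal type. The proof compares twisted gamma factors along a one-parameter family of twists and concludes with a character-sum estimate. The description carries over to $p$-adic fields when the depth is less than the absolute ramification index.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field whose residue field $k$ has $q$ elements and characteristic $p$. The local Langlands correspondence \cite{LRS,HT,He00} attaches to each supercuspidal representation $\pi$ of $\GL(n,F)$ an irreducible $n$-dimensional representation $\sigma_\pi$ of the Weil group $W_F$. Every such $\pi$ is compactly induced from an explicit type \cite{BK}, and it is a long-standing problem to read off $\sigma_\pi$ from that type.

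When $p\nmid n$, the answer is given by admissible pairs \cite{Moy,BH05}. When $p\mid n$, the parameter need not be induced from a quasi-character, and much less is known. Prime degree was studied by Kutzko \cite{Ku}, Henniart \cite{He84} and M{\oe}glin \cite{Moe}. In arbitrary degree, Bushnell--Henniart \cite{BH14a} and Imai--Tsushima \cite{IT} found the parameters of Swan conductor one. The next case is that of \emph{Carayol representations} \cite{Ca}, whose Swan conductor $m$ is prime to $n$. For $n$ a power of $p$, Bushnell and Henniart \cite{BH19} computed their Herbrand functions and described the structure of $\sigma_\pi$ on the ramification subgroups. To our knowledge, no construction of $\sigma_\pi$ from the type has been given for general $n$ and $m$.

We give one when $F=k((t))$. A Carayol representation comes with a totally ramified extension $E=F[\beta]$ of degree $n$, where $\beta$ has valuation $-m$, and with a simple character $\theta$, which restricts to a character of $U_E^1$. The extension $E/F$ is wild and may be inseparable. However, $E$ is tame over a different subfield, namely $k((t/\beta))$.

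Below, $\FT$ is Laumon's local Fourier transform, an explicitly invertible functor from Galois representations of $k((t))$ to those of $k((t'))$ with slopes less than one. We write $[\beta,\cdot)_E$ for the Artin--Schreier character of $E^\times$ defined by $\beta$. The remaining notation is standard and is fixed in Section~\ref{Notation}.

\begin{theorem}\label{Main1}
Suppose that $F=k((t))$ and $p\mid n$. Let $\pi$ be a Carayol representation of $\GL(n,F)$ with Swan conductor $m$, whose central character $\omega_\pi$ has finite order. Put
\[
N=n+m,\qquad t'=t/\beta,\qquad F'=k((t'))\subset E.
\]
Then $E/F'$ is totally tamely ramified of degree $N$, and
\[
\FT\sigma_\pi\cong\Ind_{E/F'}\xi,
\]
where $\xi$ is the unique quasi-character of $E^\times$ such that
\begin{enumerate}
\item $\xi(x)=\theta(x)\,[\beta,x)_E$ for $x\in U_E^1$;
\item $\xi(ct')=(-1)^Nq^{n/2}\,\varkappa_{E/F'}(ct')\,\omega_\pi(ct)\,\epsilon(\pi,\psi_F)$ for $c\in k^\times$;
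\item $\xi(\beta)=(-1)^m\lambda_{E/F'}(\psi_{F'})\,[\beta,t')_E\,G(\xi,\beta)\,\epsilon(\pi,\psi_F)^{-1}$.
\end{enumerate}
\end{theorem}

The Gauss sum $G(\xi,\beta)$ depends only on (1), and $\epsilon(\pi,\psi_F)$ is a finite sum computed from the type. The condition on $\omega_\pi$ can always be met by an unramified twist. Inverting $\FT$ realizes $\sigma_\pi$ in the local monodromy of an explicit one-variable exponential sum (Remark~\ref{Sums}). For odd $m$, the three conditions combine into a single formula (Remark~\ref{Odd}).

Now let $\widetilde F/\mathbb Q_p$ be a finite extension with residue field $k$ and absolute ramification index $e_0$. A Carayol type over $\widetilde F$ of depth $m/n<e_0$ involves only the ring $\cO_{\widetilde F}/p\cong k[t]/t^{e_0}$, so it has a counterpart over $F=k((t))$. Deligne \cite{De84} identified the Galois representations of the two fields in the same range of depths.

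\begin{theorem}\label{Main2}
Suppose that $p\mid n$. Let $\widetilde\pi$ be a Carayol representation of $\GL(n,\widetilde F)$ of depth less than $e_0$, and let $\pi$ be its counterpart over $F$. Then Deligne's identification carries $\sigma_{\widetilde\pi}$ to $\sigma_\pi$. Hence Theorem~\ref{Main1} determines $\sigma_{\widetilde\pi}$.
\end{theorem}

For example, this covers all Swan conductors $m<n$ prime to $n$ over $\mathbb Q_p$. We do not treat $p$-adic representations of depth at least $e_0$, nor wild representations that are not twists of Carayol representations.

The proof rests on an idea of Adrian, Horzepa and Luo \cite{AHL}. For certain tame representations, they show that the gamma factors twisted by simple supercuspidals give the values of the admissible character along an affine line. Katz's character-sum estimate then shows that these values determine the character. The evaluation of twisted gamma factors at a characteristic polynomial goes back to \cite{ALST,Ad,AS}. We find such a line on both sides of the Fourier transform, one side being wild, and prove that the transform preserves the values along it.

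Parameters were identified through twisted gamma factors in \cite{AL,BH14a,LS}. Henniart \cite{He88} combined the local Fourier transform with close local fields to count Galois representations. Formula (1) is modelled on the stationary phase formula for induced representations, due to Fu \cite{Fu} and Abbes--Saito \cite{AbS}, which we do not use. Here the cuspidal type takes the place of the inducing character.

Section~\ref{Notation} collects the background. Section~\ref{Construction} describes Carayol representations and the family of twists. Section~\ref{Gamma} contains the computations of twisted factors, and Section~\ref{Proofs} deduces the two theorems.

\section{Notation and background}\label{Notation}

\subsection{Notation}

For a local field $K$ we use the usual symbols $\cO_K$, $\cP_K$, $U_K^i$, $v_K$ and $W_K$, and we write $q_K$ for the size of the residue field $k_K$. Class field theory sends uniformizers to geometric Frobenius elements. Additive characters $\psi_K$ have conductor $\cP_K$, and on a tame extension we use the composite with the trace.

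Until Subsection~\ref{CharZero}, $F=k((t))$ and $F'=k((t'))$. Fix a non-trivial character $\psi$ of $k$. For a differential form $\omega$ on a local field $K\supset k$, put $\langle\omega\rangle_K=\psi(\tr_{k_K/k}\res\omega)$. Set
\[
\psi_F(x)=\langle x\,\dd t/t\rangle_F,\qquad \psi_{F'}(x)=\langle x\,\dd t'/t'\rangle_{F'}.
\]
For a finite extension $K/F$ we have $\psi_F(\tr_{K/F}x)=\langle x\,\dd t/t\rangle_K$. Both sides are $1$ if $K/F$ is inseparable.

The Artin--Schreier symbol is $[b,x)_K=\langle b\,\dd x/x\rangle_K$. Its values are $p$-th roots of unity, so it may be raised to any exponent in $\mathbb Z_{(p)}$. For a finite extension $L/K$,
\begin{equation}\label{Symbol1}
[b,x)_L=[b,\Nm_{L/K}x)_K\quad(b\in K),\qquad [b,x)_L=[\tr_{L/K}b,x)_K\quad(x\in K^\times).
\end{equation}
If $v_K(b)=-i<0$ and $x\in\cP_K^{\lfloor i/2\rfloor+1}$, then $bx\,\dd x$ has no pole, and therefore
\begin{equation}\label{Symbol2}
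[b,1+x)_K=\langle b\,\dd x\rangle_K=\langle-x\,\dd b\rangle_K.
\end{equation}

\begin{lemma}\label{Binomial}
Let $L=K[a]$ have degree $d\ge2$ over $K$, with $a^d\in K$. Let $b\in K^\times$ be such that $w=a/b\in\cP_L$. Then $\tr_{L/K}a=0$, $\Nm_{L/K}(1+w)=1-(-w)^d$, and
\[
[a,1+w)_L^{\,d}=[b,1-(-w)^d)_K^{-d}.
\]
\end{lemma}

\begin{proof}
The characteristic polynomial of $w$ is $X^d-w^d$, which gives the trace and the norm. The last identity is trivial if $p\mid d$. Otherwise, write
\[
\frac{a\,\dd w}{1+w}=b\,\dd w-\frac{b\,\dd w}{1+w}.
\]
We have $\langle b\,\dd w\rangle_L=\langle-\tr_{L/K}(w)\,\dd b\rangle_K=1$, and \eqref{Symbol1} finishes the proof.
\end{proof}

\subsection{Local factors}

We write $\epsilon(V,\psi_K)$ for the epsilon factor at $s=0$, taken with the self-dual measure. If $V$ has no inertia invariants and has Swan conductor $r$, then $\gamma(s,V,\psi_K)=q_K^{-rs}\epsilon(V,\psi_K)$. It is therefore enough to work with $\epsilon$. Replacing $\psi_K$ by $\psi_K^{-1}$ multiplies $\epsilon(V,\psi_K)$ by $\det V(-1)$.

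For a tame extension $L/K$, let $\lambda_{L/K}(\psi_K)$ be the Langlands constant and let $\varkappa_{L/K}=\det\Ind_{L/K}1$, a character of order at most two. Then
\[
\epsilon(\Ind_{L/K}V,\psi_K)=\lambda_{L/K}(\psi_K)^{\dim V}\epsilon(V,\psi_L),\qquad
\det\Ind_{L/K}\chi=\varkappa_{L/K}\,\chi|_{K^\times}.
\]

Let $\chi$ be a quasi-character of $K^\times$ with Swan conductor $i\ge1$. An element $b$ \emph{represents} $\chi$ if $\chi(1+x)=\psi_K(bx)$ for $x\in\cP_K^{\lfloor i/2\rfloor+1}$. Such elements form a single coset of $U_K^{\lceil i/2\rceil}$. We have \cite[\S23]{BH06}
\begin{equation}\label{EpsChar}
\epsilon(\chi,\psi_K)=q_K^{i/2}\chi(b)^{-1}\psi_K(b)\,G(\chi,b),
\end{equation}
where $G(\chi,b)=1$ for odd $i$, while for even $i$
\[
G(\chi,b)=q_K^{-1/2}\sum_{x\in U_K^{i/2}/U_K^{i/2+1}}\chi(x)^{-1}\psi_K(b(x-1)).
\]
For a tame representation $W$ we have \cite{DH}
\begin{equation}\label{EpsTame}
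\epsilon(\chi\otimes W,\psi_K)=\epsilon(\chi,\psi_K)^{\dim W}\det W(b)^{-1}.
\end{equation}

Finally, put $\epsilon_0(V,\psi_K)=\epsilon(V,\psi_K)\det(-\Frob\mid V^{I_K})$, where $I_K$ is the inertia group. This is multiplicative in exact sequences. For a tame quasi-character $\chi$,
\begin{equation}\label{EpsZero}
\epsilon_0(\chi,\psi_K)=q_K^{-1/2}\sum_{x\in k_K^\times}\chi(x)^{-1}\psi_K(x).
\end{equation}
Irreducible tame representations are induced from quasi-characters of unramified extensions. Hence \emph{for tame $V$, the factor $\epsilon_0(V,\psi_K)$ depends only on the semisimplification of $V|_{I_K}$}.

\subsection{The local Fourier transform}

Fix a prime $\ell\ne p$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. Let $\cL(f)$ be the Artin--Schreier sheaf with trace function $\psi(f)$. Its local monodromy at each place is $[f,\cdot)$. For a character $\kappa$ of $k^\times$, let $\cK_\kappa$ be the Kummer sheaf with trace function $\kappa$. Cohomology is taken over $\bar k$.

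For a lisse sheaf $C$ on $\Gm=\operatorname{Spec}k[x^{\pm1}]$, let $C_{(0)}$ and $C_{(\infty)}$ be its local monodromy representations, and put
\[
D(C)=\det\bigl(-\Frob\mid R\Gamma_c(\Gm,C)\bigr)^{-1}.
\]
Laumon's product formula \cite[3.2.1.1]{La} reads
\begin{equation}\label{Product}
D(C)=\epsilon_0(C_{(0)},\dd x/x)\,\epsilon_0(C_{(\infty)},\dd x/x),
\end{equation}
where a form $\omega$ stands for the additive character $f\mapsto\langle f\omega\rangle$.

Suppose that $C$ has rank one. By reciprocity, $C_{(0)}$ and $C_{(\infty)}$ are mutually inverse on $k^\times x^{\mathbb Z}$. If both are tame, reciprocity for the function $1-c/x$ gives
\begin{equation}\label{Reciprocity}
\tr(\Frob_c\mid C)=C_{(\infty)}(-c/x),\qquad c\in k^\times.
\end{equation}

For $\mu\in k^\times$, let $[\mu]^*$ denote pullback by $t\mapsto\mu t$, or by $t'\mapsto\mu t'$. Let $\FT=\FT^{(0,\infty)}$ be the local Fourier transform with kernel $\cL(t/t')$. The following facts are in \cite[2.2.2, 2.3, 2.4.3, 2.5.3]{La}. The existence of $A$ is the Katz--Gabber theorem \cite{Ka86}.

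\begin{theorem}[Laumon]\label{Laumon}
\leavevmode
\begin{enumerate}
\item The functor $\FT$ is an equivalence from $\ell$-adic Galois representations of $F$ to those of $F'$ with slopes less than $1$. It commutes with $[\mu]^*$ and with finite extension of $k$. If $V$ has dimension $d$ and Swan conductor $r$, then $\FT V$ has dimension $d+r$ and Swan conductor $r$.
\item Suppose that $V$ has no invariants under wild inertia. There is a lisse sheaf $A$ on $\operatorname{Spec}k[t^{\pm1}]$, tame at $\infty$, with $A_{(0)}=V$. Let $\widehat A$ be the sheaf on the $y$-line with stalks $H^1_c(\Gm,A\otimes\cL(ty))$; the other cohomology groups vanish. Then $\widehat A$ is lisse on $\Gm$, and $\widehat A_{(\infty)}=\FT V$ with $t'=1/y$.
\item The representation $\widehat A_{(0)}$ is tame. On inertia and up to semisimplification, it is the sum of $r$ trivial characters and of $A_{(\infty)}$, where $1/t$ is identified with $y$.
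\end{enumerate}
\end{theorem}

\subsection{A character-sum estimate}

Let $\chi$ be a non-trivial character of $(k[X]/f)^\times$, extended by zero. Then
\[
\Bigl|\sum_{c\in k}\chi(X-c)\Bigr|\le(\deg f-1)\sqrt q.
\]
For irreducible $f$ this is the estimate of Katz \cite{Ka89} used in \cite{AHL}. For arbitrary $f$ it follows from Weil's theorem; see \cite[\S2]{Wan}. We need the case $f=X^{m+1}$.

\begin{lemma}\label{Katz}
Let $\delta$ be a character of $1+Xk[[X]]$ that is trivial on $1+X^{m+1}k[[X]]$, and let $g\ge1$ satisfy $q-1>gm\sqrt q$. If $\delta(1-\nu^gX)$ is independent of $\nu\in k^\times$, then $\delta=1$.
\end{lemma}

\begin{proof}
Suppose $\delta\ne1$. Extend $\delta$ to $(k[X]/X^{m+1})^\times$ by an arbitrary character of $k^\times$. The estimate shows that $\sum_{c\in k^\times}\kappa(c)\delta(1-cX)$ has absolute value at most $m\sqrt q$, for every character $\kappa$ of $k^\times$. Summing over those $\kappa$ with $\kappa^g=1$ gives
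\[
q-1=\Bigl|\sum_{\nu\in k^\times}\delta(1-\nu^gX)\Bigr|\le gm\sqrt q,
\]
a contradiction.
\end{proof}

\section{Construction of Carayol representations and their twists}\label{Construction}

In the first two subsections, $K$ is a local field of arbitrary characteristic.

\subsection{Cuspidal types}

Let $d\ge2$. A supercuspidal representation of $\GL(d,K)$, or an irreducible $d$-dimensional representation of $W_K$, is called \emph{Carayol} if its Swan conductor $r$ is prime to $d$. Its depth, or slope, is then $r/d$.

Let $\fA$ be an Iwahori order in the algebra of $d\times d$ matrices, with radical $\fP$, and put $U^i=1+\fP^i$. For a matrix $\alpha$, write $\psi_\alpha(x)=\psi_K(\tr\alpha(x-1))$. By \cite{Ca,BK}, a Carayol representation has the form
\[
\pi=\ind_{\mathbf J}^{\GL(d,K)}\Lambda,\qquad \mathbf J=K[\alpha]^\times U^{\lceil r/2\rceil}.
\]
Here $\alpha\fA=\fP^{-r}$, and $K[\alpha]$ is a totally ramified extension of degree $d$ whose multiplicative group normalizes $\fA$. The group $U^1_{K[\alpha]}U^{\lfloor r/2\rfloor+1}$ acts on $\Lambda$ through a character $\theta$, the \emph{simple character}, which equals $\psi_\alpha$ on $U^{\lfloor r/2\rfloor+1}$. If $r$ is odd, then $\Lambda$ is one-dimensional. We call $(\alpha,\theta|_{U^1_{K[\alpha]}})$ a \emph{datum} of $\pi$, and also of $\sigma_\pi$. If $r=1$, one may choose $\alpha$ so that $\alpha^d$ is a root of unity times the inverse of a prescribed uniformizer.

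The Godement--Jacquet factor is given by the following formula; see \cite{Bu} and \cite[6.1]{BH99}.

\begin{theorem}\label{Gauss}
Let $\pi=\ind_{\mathbf J}^{\GL(d,K)}\Lambda$ be a twist of a Carayol representation by a quasi-character. Suppose that $M\ge1$ and $z\in\mathbf J$ satisfy $z\fA=\fP^{-M}$, that $U^{\lceil M/2\rceil}\subset\mathbf J$, and that $U^{\lfloor M/2\rfloor+1}$ acts on $\Lambda$ through $\psi_z$. Put $Q=U^{\lceil M/2\rceil}/U^{\lfloor M/2\rfloor+1}$. Then the operator
\[
q_K^{M/2}|Q|^{-1/2}\sum_{x\in Q}\Lambda(zx)^{-1}\psi_K(\tr zx)
\]
is the scalar $\epsilon(\pi,\psi_K)$.
\end{theorem}

\subsection{Tame base change}

Tame lifts of simple characters are defined in \cite[\S\S7--9]{BH96}. They correspond to restriction of Langlands parameters, in every characteristic, by \cite[6.2]{BH14b}; see also \cite{BH03}. When the lift is unique, this gives the following statement.

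\begin{theorem}[Bushnell--Henniart]\label{Lift}
Let $V$ be a $d$-dimensional Carayol representation of $W_K$ with datum $(\alpha,\theta)$. Let $L/K$ be a finite tame extension whose ramification index is prime to $d$. Then $L[\alpha]=L\otimes_KK[\alpha]$ is a field, and $V|_{W_L}$ is a Carayol representation with datum $(\alpha,\theta\circ\Nm_{L[\alpha]/K[\alpha]})$.
\end{theorem}

\subsection{The twisting representations}\label{Twists}

From now on, $p\mid n$, and $\pi$ is as in Theorem~\ref{Main1}, with datum $(\beta,\theta)$ and $E=F[\beta]$. Since $p\nmid m$, the integer $N=n+m$ is prime to $p$ and to $m$. As $v_E(t/\beta)=N$, the extension $E/F'$ is totally tamely ramified of degree $N$.

Choose positive integers $e$ and $j$ with
\begin{equation}\label{Bezout}
em-jn=1,\qquad e\ge2,\qquad p\nmid j.
\end{equation}
This is possible because $(e,j)$ may be replaced by $(e+n,j+m)$. Note that $p\nmid e$. Put $e'=e+j$, so that $e'm-jN=1$.

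Let $K=k((u))$ with $u^e=t$. For $\nu\in k^\times$, define
\[
a_\nu=-\nu^ju^{-j},\qquad \chi_\nu=[a_\nu,\cdot)_K^{e/j},\qquad \tau_\nu=\Ind_{K/F}\chi_\nu.
\]
By \eqref{Symbol2}, $a_\nu$ represents $\chi_\nu$. The representation $\tau_\nu$ has dimension $e$ and the single slope $j/e$, so it is irreducible and Carayol. Moreover,
\begin{equation}\label{TauFacts}
(-a_\nu)^e=\nu^{ej}t^{-j},\qquad \tau_\nu=[\nu^{-e}]^*\tau_1.
\end{equation}
Finally, put $\tau_\nu'=[-1]^*\FT\tau_\nu$. This is a Carayol representation of $W_{F'}$ of dimension $e'$ and Swan conductor $j$.

\section{Computation of twisted gamma factors}\label{Gamma}

\subsection{Twisting by quasi-characters}

In the next lemma, $K$ is again an arbitrary local field.

\begin{lemma}\label{Twist}
Let $\varrho$ be a Carayol representation of $\GL(d,K)$ with Swan conductor $r$ and datum $(\alpha,\vartheta)$. Let $\chi$ be a quasi-character of $K^\times$ with Swan conductor $i$, represented by $b$, where $b=0$ if $i=0$.
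\begin{enumerate}
\item If $id<r$, then
\[
\epsilon(\chi\varrho,\psi_K)=\epsilon(\varrho,\psi_K)\,\vartheta(1+b/\alpha)^{-1}\chi(\det(\alpha+b))^{-1}\psi_K(db).
\]
\item If $id>r$, then, with a constant $C$ depending only on $\chi$, $b$, $d$ and $\psi_K$,
\[
\epsilon(\chi\varrho,\psi_K)=C\,\omega_\varrho(b)^{-1}\vartheta(1+\alpha/b)^{-1}\chi(\det(1+\alpha/b))^{-1}\psi_K(\tr\alpha).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The eigenvalues of $X\in\fP^l$ have valuation at least $l/d$. If $l>id/2$, it follows that $\tr X\in\cP_K^{\lfloor i/2\rfloor+1}$ and that $\det(1+X)\equiv1+\tr X$ modulo $\cP_K^{i+1}$. Hence $\chi\circ\det=\psi_b$ on $U^l$ for such $l$. Writing $\varrho=\ind\Lambda$, we may therefore apply Theorem~\ref{Gauss} to $\Lambda\otimes(\chi\circ\det)$, with $M=\max(r,id)$ and $z=\alpha+b$.

In case (1), $\chi\circ\det=\psi_b$ on all of $U^{\lceil M/2\rceil}$. Also $z=\alpha(1+b/\alpha)$, and the second factor acts on $\Lambda$ through $\vartheta$. Since
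\[
\psi_K(\tr zx)=\psi_K(\tr\alpha x)\,\psi_K(db)\,\psi_b(x),
\]
the term indexed by $x$ is the corresponding term for $\varrho$, multiplied by the stated factor.

In case (2), $U^{\lceil M/2\rceil}$ acts on $\Lambda$ through $\psi_\alpha$. Now $z=b(1+\alpha/b)$ and
\[
\psi_K(\tr zx)=\psi_K(\tr bx)\,\psi_K(\tr\alpha)\,\psi_\alpha(x).
\]
The term indexed by $x$ is thus $\chi(\det bx)^{-1}\psi_K(\tr bx)$ times the expression that follows $C$ in the statement.
\end{proof}

Let $V$ be a Carayol representation of $W_F$ of dimension $d$ and Swan conductor $r$, with datum $(\alpha,\vartheta)$. Let $\lc(V)\in k^\times$ be the reduction of the unit $\alpha^dt^r$. Since $r$ is prime to $d$, the characteristic polynomial of $\alpha$ shows that $\det\alpha\equiv(-1)^{d-1}\alpha^d$ modulo $U^1$. By Lemma~\ref{Twist}(1), every tame quasi-character $\chi$ satisfies
\begin{equation}\label{Leading}
\epsilon(V\otimes\chi,\psi_F)=\chi\bigl((-1)^{d-1}\lc(V)\,t^{-r}\bigr)^{-1}\epsilon(V,\psi_F).
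\end{equation}
This formula characterizes $\lc(V)$, and it shows that $\lc([-1]^*V)=(-1)^r\lc(V)$. Suppose that $V$ is induced from a quasi-character of a totally tamely ramified extension, represented by $b$. Then \eqref{EpsTame} shows that $\lc(V)$ is the reduction of $b^dt^r$. The same definitions apply over $F'$.

\begin{proposition}\label{TameFourier}
Let $V$ be a Carayol representation of $W_F$ with finite image, dimension $d$ and Swan conductor $r$. Then:
\begin{enumerate}
\item $\det\FT V(ct')=(-1)^{d+r}q^{d/2}\epsilon(V,\psi_F)\det V(ct)$ for $c\in k^\times$;
\item $\epsilon(\FT V,\psi_{F'})=(-\sqrt q)^r\epsilon(V,\psi_F)$;
\item $\lc(\FT V)=\lc(V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $A$ as in Theorem~\ref{Laumon}. Part (1) is Laumon's formula \cite[3.5.1.1]{La}, and we rederive it to fix the normalization. For $c\in k^\times$, the sheaf $\cL(ct)$ is trivial at $0$. At $\infty$ it is represented by $-ct$ with respect to $\dd t/t$, and its epsilon factor is $q^{1/2}$ by \eqref{EpsChar}. From \eqref{Product} and \eqref{EpsTame} we get
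\[
\det(-\Frob_c\mid\widehat A)=\epsilon(V,\psi_F)\,q^{d/2}\det A_{(\infty)}(-ct)^{-1}
=\epsilon(V,\psi_F)\,q^{d/2}\det V(-ct).
\]
The character $\det\FT V$ is tame, because its slope is an integer less than $1$. By \eqref{Reciprocity}, the left side is $(-1)^{d+r}\det\FT V(-ct')$. This proves (1). In particular, $\det\FT V$ and $\det V$ agree on $k^\times$.

Let $\kappa$ be a character of $k^\times$, and put $g=\sum_{x\in k^\times}\kappa(x)^{-1}\psi(x)$. The substitution $x=ty$ and the K\"unneth formula give
\[
R\Gamma_c(\Gm,\widehat A\otimes\cK_{\kappa^{-1}})\cong R\Gamma_c(\Gm,A\otimes\cK_\kappa)\otimes H^1_c(\Gm,\cK_{\kappa^{-1}}\otimes\cL(x)).
\]
The first factor is concentrated in degree one, where it has dimension $r$. The second is a line on which Frobenius acts by $-g$. Thus
\begin{equation}\label{Mellin}
D(\widehat A\otimes\cK_{\kappa^{-1}})=(-g)^rD(A\otimes\cK_\kappa).
\end{equation}

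Define tame characters by $\kappa_F(-ct)=\kappa_{F'}(-ct')=\kappa(c)^{-1}$ for $c\in k^\times$. By \eqref{Reciprocity}, they are the monodromies of $\cK_\kappa$ at $t=0$ and of $\cK_{\kappa^{-1}}$ at $y=\infty$. Put $W=(A\otimes\cK_\kappa)_{(\infty)}$. The product formula, Theorem~\ref{Laumon}(3) and \eqref{EpsZero} yield
\begin{align*}
D(A\otimes\cK_\kappa)&=\epsilon(V\otimes\kappa_F,\dd t/t)\,\epsilon_0(W,\dd t/t),\\
D(\widehat A\otimes\cK_{\kappa^{-1}})&=\epsilon(\FT V\otimes\kappa_{F'},-\dd t'/t')\,(q^{-1/2}g)^r\,\epsilon_0(W,-\dd t/t).
\end{align*}
Removing the two minus signs in the second line contributes
\[
\det\FT V(-1)\,\kappa(-1)^{d+r}\cdot\det V(-1)\,\kappa(-1)^d=\kappa(-1)^r.
\]
Hence \eqref{Mellin} becomes
\[
\epsilon(\FT V\otimes\kappa_{F'},\psi_{F'})=(-\kappa(-1)\sqrt q)^r\,\epsilon(V\otimes\kappa_F,\psi_F).
\]
The case $\kappa=1$ is (2). Dividing by that case and using \eqref{Leading}, we find
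\[
\kappa\bigl((-1)^{d-1}\lc(\FT V)\bigr)=\kappa(-1)^r\kappa\bigl((-1)^{d+r-1}\lc(V)\bigr)
\]
for all $\kappa$. This is (3).
\end{proof}

\subsection{Twisting by the representations $\tau_\nu$}

We return to the notation of Subsection~\ref{Twists}. Put
\[
T=t^{-j}\beta^{-e},\qquad \eta=\theta\cdot[\beta,\cdot)_E^{-e/j}\quad\text{on }U_E^1.
\]
By \eqref{Bezout}, $T$ is a uniformizer of $E$.

\begin{proposition}\label{Automorphic}
There is a constant $C\ne0$ such that, for all $\nu\in k^\times$,
\[
\epsilon(\sigma_\pi\otimes\tau_\nu,\psi_F)=C\,\eta(1-\nu^{ej}T)^{-1}.
\]
\end{proposition}

\begin{proof}
The left side equals $\lambda_{K/F}(\psi_F)^n\epsilon(\sigma_\pi|_{W_K}\otimes\chi_\nu,\psi_K)$. By Theorem~\ref{Lift}, $\sigma_\pi|_{W_K}$ has datum $(\beta,\theta\circ\Nm_{KE/E})$. Its Swan conductor is $em>jn$. Put $w=a_\nu/\beta$. Since $\psi_K(na_\nu)=1$, Lemma~\ref{Twist}(1) gives
\begin{equation}\label{Raw}
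\epsilon(\sigma_\pi\otimes\tau_\nu,\psi_F)=C\,\theta\bigl(\Nm_{KE/E}(1+w)\bigr)^{-1}\chi_\nu\bigl(\Nm_{KE/K}(\beta+a_\nu)\bigr)^{-1},
\end{equation}
with $C$ independent of $\nu$. Lemma~\ref{Binomial} and \eqref{TauFacts} show that $\Nm_{KE/E}(1+w)=1-\nu^{ej}T$ and $\tr_{KE/E}a_\nu=0$. Using \eqref{Symbol1} and Lemma~\ref{Binomial} again,
\[
\chi_\nu\bigl(\Nm_{KE/K}(\beta+a_\nu)\bigr)=[a_\nu,\beta)_{KE}^{e/j}\,[a_\nu,1+w)_{KE}^{e/j}=[\beta,1-\nu^{ej}T)_E^{-e/j}.\qedhere
\]
\end{proof}

The Fourier transform preserves these factors up to a constant.

\begin{proposition}\label{Plancherel}
Let $\sigma$ be a Carayol representation of $W_F$ with finite image, dimension $n$ and Swan conductor $m$. Then the quotient
\[
\epsilon(\FT\sigma\otimes\tau_\nu',\psi_{F'})\big/\epsilon(\sigma\otimes\tau_\nu,\psi_F)
\]
is independent of $\nu\in k^\times$.
\end{proposition}

\begin{proof}
Let $A$ and $B$ extend $\sigma$ and $\tau_1$ as in Theorem~\ref{Laumon}. Put $B_\nu=[\nu^{-e}]^*B$, and let $C_\nu$ be the pullback of $\widehat{B_\nu}$ under $y\mapsto-y$. The sheaves $C_\nu$ are multiplicative translates of $C_1$, and $(C_\nu)_{(\infty)}=\tau_\nu'$. Integrating $\cL(y(t_1-t_2))$ over $y$ first, we obtain the Plancherel isomorphism
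\[
R\Gamma_c(\mathbb A^1,\widehat A\otimes C_\nu)\cong R\Gamma_c(\Gm,A\otimes B_\nu)(-1).
\]
The stalk of $\widehat A\otimes C_\nu$ at $y=0$ does not depend on $\nu$. Neither does the Euler characteristic of $A\otimes B_\nu$, since the slopes $m/n$ and $j/e$ are different. So $D(\widehat A\otimes C_\nu)/D(A\otimes B_\nu)$ is independent of $\nu$.

Apply \eqref{Product} to both terms. The monodromies at $t=\infty$ and at $y=0$ are tame. Multiplicative translation does not change the semisimplified restriction to inertia of a tame representation, so these two local factors are independent of $\nu$. The other two local representations are $\sigma\otimes\tau_\nu$ and $\FT\sigma\otimes\tau'_\nu$. They have positive slopes, so $\epsilon_0=\epsilon$ for them. Passing from $\dd y/y$ to $\dd t'/t'$ multiplies the second factor by the value of its determinant at $-1$, which is also independent of $\nu$.
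\end{proof}

\subsection{Twisting by the representations $\tau'_\nu$}

We first identify $\tau'_\nu$ as the base change of a simple supercuspidal parameter. It may have dimension divisible by $p$, and this always happens when $p=2$.

\begin{lemma}\label{Simple}
Suppose that $k$ contains the $j$-th roots of unity. Then $\tau_\nu'$ has a datum $(a,[a,\cdot)^{e'/j})$ in which $(-a)^{e'}=\nu^{ej}t'^{-j}$.
\end{lemma}

\begin{proof}
If $\zeta^j=1$, the automorphism $u\mapsto\zeta u$ fixes $a_\nu$. Since $e$ is prime to $j$, the representation $\tau_\nu$ is invariant under $[\zeta]^*$ for every such $\zeta$. The same is then true of $\tau'_\nu$.

Put $t_0=t'^j$ and $F_0=k((t_0))$. The extension $F'/F_0$ is cyclic, so $\tau_\nu'$ extends to an irreducible representation $\tau_0$ of $W_{F_0}$. Its slope is $1/e'$, so its Swan conductor is one. Use the additive character $x\mapsto\langle j^{-1}x\,\dd t_0/t_0\rangle$ of $F_0$, whose composite with the trace is $\psi_{F'}$. Then $\tau_0$ has a datum $(a,\vartheta)$ with $a^{e'}=c\,t_0^{-1}$ for some $c\in k^\times$. For $x\in\cP_{F_0[a]}$, we get from \eqref{Symbol2} that
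\[
\vartheta(1+x)=\langle j^{-1}ax\,\dd t_0/t_0\rangle=\langle-x\,\dd a\rangle^{e'/j}=[a,1+x)^{e'/j}.
\]
By Theorem~\ref{Lift} and \eqref{Symbol1}, $(a,[a,\cdot)^{e'/j})$ is a datum of $\tau'_\nu$. Finally, Proposition~\ref{TameFourier}(3) and \eqref{TauFacts} give
\[
c=\lc(\tau_\nu')=(-1)^j\lc(\tau_\nu)=(-1)^{e+j}\nu^{ej}.\qedhere
\]
\end{proof}

By a \emph{tame triple} $(E_1,\xi_1,\beta_1)$ we mean a totally ramified extension $E_1/F'$ of degree $N$, a quasi-character $\xi_1$ of $E_1^\times$ with Swan conductor $m$, and an element $\beta_1$ representing $\xi_1$. To it we attach
\begin{equation}\label{Triple}
T_1=t'^{-j}\beta_1^{-e'},\qquad S_1=t'^m\beta_1^N,\qquad \eta_1=\xi_1\cdot[\beta_1,\cdot)^{-e'/j}\quad\text{on }U^1_{E_1}.
\end{equation}
Since $e'm-jN=1$, the element $T_1$ is a uniformizer, $S_1$ is a unit, and
\begin{equation}\label{Inverse}
\beta_1=T_1^{-m}S_1^{-j},\qquad t'=T_1^NS_1^{e'}.
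\end{equation}

\begin{proposition}\label{Galois}
Suppose that $k$ contains the $j$-th roots of unity, and let $(E_1,\xi_1,\beta_1)$ be a tame triple. Then the $(q-1)$-th power of
\[
\epsilon(\Ind_{E_1/F'}\xi_1\otimes\tau_\nu',\psi_{F'})\;\eta_1(1-\nu^{ej}T_1)
\]
is independent of $\nu\in k^\times$.
\end{proposition}

\begin{proof}
Up to a constant, the epsilon factor is that of $\xi_1\otimes\tau'_\nu|_{W_{E_1}}$. Since $N$ is prime to $e'$, Lemma~\ref{Simple} and Theorem~\ref{Lift} show that $\tau'_\nu|_{W_{E_1}}$ has datum $(a,[a,\cdot)^{e'/j})$. Its Swan conductor is $jN<me'$. Put $w=a/\beta_1$. We have $\tr a=0$, so by Lemma~\ref{Twist}(2) the epsilon factor is a constant multiple of
\[
\det\tau'_\nu(\Nm_{E_1/F'}\beta_1)^{-1}\,[a,1+w)^{-e'/j}\,\xi_1\bigl(\Nm_{E_1[a]/E_1}(1+w)\bigr)^{-1}.
\]
By Lemma~\ref{Binomial}, the norm of $1+w$ is $1-\nu^{ej}T_1$, and the last two factors multiply to $\eta_1(1-\nu^{ej}T_1)^{-1}$. The characters $\det\tau'_\nu$ are tame, and they are obtained from one another by scaling $t'$. Hence the first factor varies with $\nu$ only by $(q-1)$-th roots of unity.
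\end{proof}

\section{Proof of main results}\label{Proofs}

\subsection{Fields of characteristic $p$}

For a finite extension $k'/k$, we form $\tau_\nu$ over $k'((t))$ for $\nu\in k'^\times$. The following proposition lists exactly what the proof uses about $\sigma_\pi$.

\begin{proposition}\label{Recognition}
Let $\sigma$ be an irreducible representation of $W_F$ of dimension $n$ and Swan conductor $m$. Assume the following.
\begin{enumerate}
\item[(a)] We have $\det\sigma=\omega_\pi$, and $\epsilon(\sigma\otimes\chi,\psi_F)=\epsilon(\chi\pi,\psi_F)$ for all tame $\chi$.
\item[(b)] For every finite extension $k'/k$, the product
\[
\epsilon\bigl(\sigma|_{W_{k'F}}\otimes\tau_\nu,\psi_{k'F}\bigr)\;\eta\bigl(\Nm_{k'E/E}(1-\nu^{ej}T)\bigr)
\]
is independent of $\nu\in k'^\times$.
\end{enumerate}
Then there is a unique $\xi$ satisfying (1)--(3) of Theorem~\ref{Main1}, and $\FT\sigma\cong\Ind_{E/F'}\xi$.
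\end{proposition}

\begin{proof}
The representation $\sigma$ has finite image, since its determinant has finite order. Its transform $\FT\sigma$ is irreducible of dimension $N$, which is prime to $p$. So $\FT\sigma\cong\Ind_{E_1/F'}\xi_1$ for a tame extension $E_1/F'$ of degree $N$ \cite[Appendix]{BH05}. The residue degree of $E_1/F'$ divides both $N$ and the Swan conductor $m$, so it equals $1$. Any element $\beta_1$ representing $\xi_1$ therefore gives a tame triple $(E_1,\xi_1,\beta_1)$.

Let $\xi_0$ be any extension to $E^\times$ of the character $\theta\cdot[\beta,\cdot)_E$ of $U_E^1$. For $x\in\cP_E^{\lfloor m/2\rfloor+1}$, \eqref{Symbol2} gives
\[
\xi_0(1+x)=\langle\beta x\,\dd t/t-x\,\dd\beta\rangle=\langle\beta x\,\dd t'/t'\rangle.
\]
Thus $(E,\xi_0,\beta)$ is a tame triple as well. Since $t'=t/\beta$ and $e'=e+j$, the objects that \eqref{Triple}, attaches to it are $T$, $S=t^m\beta^n$ and $\eta$. We must show that the two triples are isomorphic on principal units.

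\emph{Step 1: the characters $\eta$ and $\eta_1$ agree.} Identify $E$ and $E_1$ with $k((X))$, by $T\mapsto X$ and $T_1\mapsto X$. Let $\delta=\eta/\eta_1$, a character of $1+Xk[[X]]$ that is trivial modulo $X^{m+1}$. Choose $k'$ containing the $j$-th roots of unity, with cardinality $q'$ satisfying $q'-1>ejm\sqrt{q'}$. Passing to $k'$ composes $\xi_1$ and $\eta_1$ with the norm, and leaves $\beta_1$ unchanged. By (b) and Propositions~\ref{Plancherel} and~\ref{Galois} over $k'$, the value
\[
(\delta\circ\Nm)^{q'-1}(1-\nu^{ej}X)
\]
is independent of $\nu\in k'^\times$. Lemma~\ref{Katz} gives $(\delta\circ\Nm)^{q'-1}=1$. The order of $\delta$ is a power of $p$, and the norm is surjective on principal units. Hence $\delta=1$. This holds for every choice of $\beta_1$.

\emph{Step 2: the units $S$ and $S_1$ agree to half precision.} Put $h=\lceil m/2\rceil$. For $x\in\cP_{E_1}^{\lfloor m/2\rfloor+1}$ we have
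\[
\eta_1(1+x)=\Bigl\langle\beta_1x\Bigl(\frac{\dd t'}{t'}+\frac{e'}{j}\,\frac{\dd\beta_1}{\beta_1}\Bigr)\Bigr\rangle=\Bigl\langle-\frac1j\,\beta_1x\,\frac{\dd T_1}{T_1}\Bigr\rangle,
\]
and the same formula holds for $\eta$. By Step 1, $\beta$ and $\beta_1$, viewed as Laurent series in $X$, agree modulo $1+X^hk[[X]]$. By \eqref{Inverse}, $S(X)^j\equiv S_1(X)^j$ modulo $X^h$. By (a), \eqref{Leading} and Proposition~\ref{TameFourier}(3),
\[
S(0)=\lc(\sigma)=\lc(\FT\sigma)=S_1(0).
\]
Since $p\nmid j$, we conclude that $S(X)\equiv S_1(X)$ modulo $X^h$.

\emph{Step 3: an isomorphism of the two extensions.} As $p\nmid N$, Step 2 shows that
\[
z\mapsto\bigl(S_1(T_1)/S(T_1z)\bigr)^{e'/N}
\]
is a well-defined contraction of $U_{E_1}^h$. Let $z$ be its fixed point, and put $T_*=T_1z$. By \eqref{Inverse}, $T_*^NS(T_*)^{e'}=t'$. So the continuous $k$-isomorphism $\phi\colon E\to E_1$ with $\phi(T)=T_*$ fixes $t'$. Moreover,
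\[
\phi(\beta)=T_*^{-m}S(T_*)^{-j}\in\beta_1U_{E_1}^h,
\]
so $\phi(\beta)$ also represents $\xi_1$.

Apply Step 1 again, with $\phi(\beta)$ in place of $\beta_1$. The uniformizer of the new triple is $\phi(T)$. Put $\xi=\xi_1\circ\phi$. Step 1 now says that $\xi\cdot[\beta,\cdot)^{-e'/j}=\eta$ on $U_E^1$, which is condition (1). Since $\phi$ is $F'$-linear, $\FT\sigma\cong\Ind_{E/F'}\xi$.

\emph{Step 4: the tame part.} We have $\det\FT\sigma=\varkappa_{E/F'}\,\xi|_{F'^\times}$, so (a) and Proposition~\ref{TameFourier}(1) give condition (2). The additive character of $E$ obtained from $\psi_{F'}$ takes the value $[\beta,t')_E$ at $\beta$. Hence \eqref{EpsChar} and Proposition~\ref{TameFourier}(2) give
\[
\lambda_{E/F'}(\psi_{F'})\,q^{m/2}\,\xi(\beta)^{-1}[\beta,t')_E\,G(\xi,\beta)=(-\sqrt q)^m\epsilon(\pi,\psi_F),
\]
which is condition (3). Finally, $\xi$ is unique: since $N$ is prime to $m$, the group $E^\times$ is generated by $U_E^1$, $k^\times t'$ and $\beta$.
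\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main1}]
The representation $\sigma_\pi$ satisfies (a), because the correspondence preserves central characters and local factors. By Theorem~\ref{Lift}, its restriction to $W_{k'F}$ has datum $(\beta,\theta\circ\Nm_{k'E/E})$. Proposition~\ref{Automorphic} over $k'$, together with \eqref{Symbol1}, then gives (b). Now apply Proposition~\ref{Recognition}.
\end{proof}

\begin{remark}\label{Odd}
Let $m$ be odd, as it always is when $p=2$. Then $\Lambda$ is a character, and Theorem~\ref{Gauss} gives $\epsilon(\pi,\psi_F)=q^{m/2}\Lambda(\beta)^{-1}[\beta,t')_E$. Conditions (1)--(3) become
\[
\xi=\Lambda|_{E^\times}\cdot[\beta,\cdot)_E\cdot(-\sqrt q)^{v_E}\cdot\Delta.
\]
Here $\Delta$ is the tame character with $\Delta|_{F'^\times}=\varkappa_{E/F'}$ and $\Delta(\beta)=\lambda_{E/F'}(\psi_{F'})$.
\end{remark}

\begin{remark}\label{Sums}
Choose a uniformizer $\varpi$ of $E$ with $t'=c\varpi^N$ for some $c\in k^\times$. Let $\cL_\xi$ be the rank one sheaf on $\operatorname{Spec}k[x^{\pm1}]$ that is tame at $\infty$ and has monodromy $\xi$ at $0$, where $x$ is identified with $\varpi$. Consider the lisse sheaf on $\Gm$ with stalks $H^1_c\bigl(\Gm,\cL_\xi\otimes\cL(-t/cx^N)\bigr)(1)$. Its trace function is
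\[
t\longmapsto-\frac1q\sum_{x\in k^\times}\xi(1-x/\varpi)^{-1}\,\psi(-t/cx^N).
\]
By Laumon's inversion formula and vanishing cycle sequence \cite[2.3.2, 2.4.3]{La}, its monodromy at $t=0$ is an extension of $\sigma_\pi$ by an unramified representation of dimension $m$.
\end{remark}

\subsection{Fields of characteristic zero}\label{CharZero}

Fix a uniformizer of $\widetilde F$. It determines an isomorphism $\cO_{\widetilde F}/p\cong\cO_F/t^{e_0}$, and hence identifications of the quotients $\cP^i/\cP^{i+e_0}$ for the two fields. Choose $\psi_{\widetilde F}$ to agree with $\psi_F$ on $\cP^{1-e_0}/\cP$.

Deligne \cite[\S\S3.5--3.7]{De84} constructs a bijection between the representations of $W_{\widetilde F}$ and those of $W_F$ with slopes less than $e_0$. It preserves dimensions, Swan conductors, tensor products and epsilon factors. It is compatible with class field theory, and with restriction to and induction from corresponding tame extensions.

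For the standard Iwahori orders, the quotients $\fP^i/\fP^{i+ne_0}$ are identified, compatibly with multiplication. So are the normalizers of the two orders modulo $U^{ne_0}$. Let $\widetilde\pi=\ind\widetilde\Lambda$ have datum $(\widetilde\beta,\widetilde\theta)$ and Swan conductor $m<ne_0$. Choose a matrix $\beta$ over $F$ that corresponds to $\widetilde\beta$ modulo $\fP^{ne_0-m}$. The uniformizer $T$ corresponds to the analogous monomial in $\widetilde\beta$, so the groups $E^\times/U_E^{ne_0}$ are identified. Hence so are the groups $\mathbf J/U^{m+1}$. In this way $\widetilde\Lambda$ becomes a type $\Lambda$ over $F$, and $\pi=\ind\Lambda$ is the \emph{counterpart} of $\widetilde\pi$.

\begin{proof}[Proof of Theorem~\ref{Main2}]
After an unramified twist, we may assume that $\omega_\pi$ has finite order. Let $\sigma$ be the representation of $W_F$ that corresponds to $\sigma_{\widetilde\pi}$. It is irreducible, of dimension $n$ and Swan conductor $m$. We verify the hypotheses of Proposition~\ref{Recognition}.

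The central characters of $\widetilde\pi$ and $\pi$ correspond. The sums in Theorem~\ref{Gauss} for their tame twists agree term by term, because $\beta x$ is needed only modulo $\fP$, and $\fP^{ne_0-m}\subset\fP$. This gives (a).

For (b), Theorem~\ref{Lift} allows us to assume $k'=k$. Let $\widetilde K/\widetilde F$ correspond to $K/F$. Since $j<em/n<ee_0$, the character $\chi_\nu$ corresponds to a character $\widetilde\chi_\nu$ of $\widetilde K^\times$, represented by a lift $\widetilde a_\nu$ of $a_\nu$. As $p\mid n$, we have $n\widetilde a_\nu\in\cP_{\widetilde K}$. Theorem~\ref{Lift} and Lemma~\ref{Twist}(1) hold in characteristic zero, so \eqref{Raw} holds over $\widetilde F$ for $\sigma_{\widetilde\pi}\otimes\Ind_{\widetilde K/\widetilde F}\widetilde\chi_\nu$.

The two factors in that formula that vary with $\nu$ depend only on the classes of $1+\widetilde a_\nu/\widetilde\beta$ and $\widetilde\beta+\widetilde a_\nu$ modulo $1+p\,\cO_{\widetilde K\widetilde E}$. They therefore equal the corresponding factors over $F$. By the computation following \eqref{Raw}, their product is $\eta(1-\nu^{ej}T)^{-1}$. Deligne's bijection preserves epsilon factors, so (b) holds.

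Proposition~\ref{Recognition} and Theorem~\ref{Main1} now give $\FT\sigma\cong\Ind_{E/F'}\xi\cong\FT\sigma_\pi$. Since $\FT$ is an equivalence, $\sigma\cong\sigma_\pi$.
\end{proof}

\end{document}
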